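\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corletter}[thmletter]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\cd}{cd}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
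\newcommand{\cE}{\mathcal E}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}

\title{Cancellation of projective modules over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13C10, 19A13, 14G17, 19B14}
\keywords{Cancellation, stably free modules, Cartier operator, imperfect fields}

\begin{document}

\begin{abstract}
For every $d\ge 2$, we determine the fields $k$ such that projective modules of rank $d$ over $d$-dimensional affine $k$-algebras are cancellative. In particular, Suslin's cancellation theorem holds over every $C_1$-field, perfect or not, and it fails over every separably closed field of characteristic $p\le d$ with $[k:k^p]>p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over a Noetherian ring $A$ of dimension $d$, a projective module $P$ of rank greater than $d$ is \emph{cancellative}: if $P\oplus A^n\cong Q\oplus A^n$, then $P\cong Q$ \cite[IV, \S3]{Bas68}. The tangent bundle of the real $2$-sphere shows that this bound of Bass cannot be lowered in general. Suslin proved that rank $d$ suffices when $A$ is an affine algebra over an algebraically closed field \cite{Sus77a}. Later he showed that stably free modules of rank $d$ over $d$-dimensional affine $k$-algebras are free, provided that each prime $\ell\le d$ satisfies one of the following conditions \cite[Theorem 2.4]{Sus82}:
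\[
\ell\ne\chr k\ \text{ and }\ \cd_\ell k\le 1,\qquad\text{or}\qquad \ell=\chr k\ \text{ and }\ k\text{ is perfect}.
\]
Bhatwadekar studied arbitrary projective modules of rank $d$ over perfect $C_1$-fields \cite{Bha03}, and Rao--van der Kallen obtained improved stability for $SK_1$ over such fields \cite{RvdK94}. For rank $d-1$ over algebraically closed fields, see \cite{FRS12,Fas25}.

This leaves two questions: what happens over imperfect fields of characteristic $p\le d$, and which of the hypotheses are necessary? We answer both. Following Kato--Kuzumaki \cite{KK86}, write $\dim_\ell k\le 1$ if
\begin{enumerate}[label=(\roman*)]
\item $\Br(k')[\ell]=0$ for every finite separable extension $k'/k$, and
\item $[k:k^\ell]\le \ell$, in case $\ell=\chr k$.
\end{enumerate}
For $\ell\neq\chr k$, this means that $\cd_\ell k\le 1$ \cite[II, \S2.3]{Ser02}.

\begin{thmletter}[Theorem \ref{thm:cancel}, Corollary \ref{cor:necessary}]\label{A}
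Let $k$ be a field and let $d\ge 2$. The following are equivalent:
\begin{enumerate}
\item every projective module of rank $d$ over an affine $k$-algebra of dimension at most $d$ is cancellative;
\item every stably free module of rank $d$ over a smooth affine $k$-algebra of dimension $d$ is free;
\item $\dim_\ell k\le 1$ for every prime $\ell\le d$.
\end{enumerate}
\end{thmletter}

A $C_1$-field satisfies (3) for all $d$. Indeed, its finite extensions have trivial Brauer group, and in characteristic $p$ every diagonal form of degree $p$ in $p+1$ variables is isotropic. Thus (1) holds over $k_0(t)$ and $k_0((t))$ for any algebraically closed field $k_0$, with no restriction on the characteristic or on the singularities.

The implication (1)$\Rightarrow$(2) is trivial. The implication (2)$\Rightarrow$(3) comes from an explicit construction.

\begin{thmletter}[Theorem \ref{thm:example}]\label{B}
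Let $L=k[T]/(f)$ be a cyclic or purely inseparable field extension of prime degree $\ell$, with $f$ monic, and let $a\in k^\times$ be an element which is not a norm from $L$. Put $U=\bP^1_k\setminus V(f)$. Then for every $d\ge \ell$, the unimodular row
\[
v_a=\left(1+(a-1)\prod_{i=1}^d\frac{T_i^\ell}{f(T_i)},\ \frac{T_1^{\ell-1}}{f(T_1)},\ \dots,\ \frac{T_d^{\ell-1}}{f(T_d)}\right)
\]
on the smooth affine variety $U^d$ has a non-free kernel.
\end{thmletter}

For example, let $k$ be a separable closure of $\bF_2(s,t)$, and take $f=T^2+s$ and $a=t$. With $x_i=1/f(T_i)$ and $y_i=T_i/f(T_i)$, we find that the row
\[
\bigl(1+(t+1)(1+sx_1)(1+sx_2),\ y_1,\ y_2\bigr)
\]
has a non-free kernel over $k[x_1,y_1,x_2,y_2]/(y_i^2+x_i+sx_i^2)_{i=1,2}$. Anisotropic boundary divisors and factorials in Chern classes were already used by Mohan Kumar \cite{MK85}, who constructed non-free stably free modules of prime rank $\ell$ in dimension $\ell+2$ over algebraically closed fields.

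The two theorems show that cancellation is not governed by the absolute Galois group of $k$.

\begin{corletter}[Corollary \ref{cor:sep}]\label{C}
Let $k$ be a separably closed field of characteristic $p>0$, and let $d\ge 2$. Condition \textup{(1)} of Theorem \ref{A} holds if and only if $d<p$ or $[k:k^p]\le p$. If $k$ is imperfect and $d\ge p$, some smooth affine $k$-algebra of dimension $d+1$ carries a non-free stably free module of rank $d$.
\end{corletter}

To prove (3)$\Rightarrow$(1), we follow Suslin's strategy of restricting a unimodular row to a curve $\Spec B$ and dividing by $d!$ in $SK_1(B)$. Over a perfect field, $p$-divisibility of $SK_1(B)$ is immediate, because the residue fields of $B$ are perfect. If $[k:k^p]=p$, then $K_2/p$ of the function field consists of the Cartier-fixed forms of top degree, and we deduce $p$-divisibility from the structure of Cartier modules over $k$ (Section \ref{sec:cartier}). In Section \ref{sec:cancel} we carry out the reduction to curves, which may be non-smooth and which need a separate argument in characteristic $2$. Section \ref{sec:example} proves Theorem \ref{B}.

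\subsection{Notation}
\begin{enumerate}
\item Rings are commutative. An affine $k$-algebra is a finitely generated one. Projective modules are finitely generated of constant rank.
\item The set of unimodular rows of length $n$ is $\Um_n(A)$, and $e=(1,0,\dots,0)$. The elementary group $E_n(A)$ acts on rows from the right. A row is \emph{completable} if it lies in $e\SL_n(A)$, or equivalently if its kernel is free of rank $n-1$.
\item The residue field at a point $x$ is $k(x)$. We write $\Omega^i_A$ for differential forms over $\bZ$, and $\cK_n$ for the Zariski sheaf associated with Quillen's $K_n$.
\end{enumerate}

\section{Cartier modules and \texorpdfstring{$SK_1$}{SK1} of curves}\label{sec:cartier}

The goal of this section is Theorem \ref{thm:divisible}. We begin with linear algebra over the ground field.

\subsection{Cartier modules over a field}

In this subsection, $k$ has characteristic $p$, with $[k:k^p]=p$ and $\dim_pk\le 1$. These conditions pass to finite separable extensions. Fix $t\in k\setminus k^p$.

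\begin{definition}[{\cite{BB11}}]
A \emph{Cartier module} over $k$ is a vector space $N$ with an additive map $\kappa\colon N\to N$ that is $p^{-1}$-linear, i.e.\ $\kappa(\lambda^pn)=\lambda\kappa(n)$.
\end{definition}

The basic example is the line $\Omega^1_k$, with Cartier operator
\[
C\Bigl(\sum_{i=0}^{p-1}\lambda_i^pt^i\dlog t\Bigr)=\lambda_0\dlog t.
\]
All $1$-forms on $k$ are closed, so the cokernel of $C-1$ on $\Omega^1_k$ is $\Br(k)[p]$ \cite[\S9.2]{GS17}. It therefore vanishes.

\begin{proposition}\label{prop:surj}
If $N$ is a finite-dimensional Cartier module over $k$, then $\kappa-1\colon N\to N$ is surjective.
\end{proposition}

\begin{proof}
We use induction on $\dim N$, for all fields $k$ as above at once. Surjectivity of $\kappa-1$ passes to quotients and extensions. It may also be checked after a finite separable extension $k'/k$. Indeed, $k'=k'^p\otimes_{k^p}k$, so $N'=k'\otimes_kN$ is a Cartier module over $k'$ with $\kappa(\lambda^p\otimes n)=\lambda\otimes\kappa(n)$. The trace $N'\to N$ is surjective and commutes with $\kappa$.

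Assume $N\neq0$, and put $D=\Hom_k(N,\Omega^1_k)$. The map $\psi\mapsto C\circ\psi$ is a bijection from $D$ onto the set of $p^{-1}$-linear maps $N\to\Omega^1_k$. Indeed, it is injective, and it is $k$-linear between spaces of dimension $p\dim N$ if $\lambda\in k$ acts on $D$ through $\lambda^p$. Hence there is a unique $p$-linear map $\tau\colon D\to D$ with
\[
C\circ\tau(\varphi)=\varphi\circ\kappa .
\]
Its formation commutes with finite separable extensions of $k$.

If $\tau$ is nilpotent, some $\varphi\ne0$ satisfies $\varphi\circ\kappa=0$. Then $\kappa(N)$ is a proper Cartier submodule, and $\kappa=0$ on the quotient. We conclude by induction.

Otherwise, the subspaces spanned by the $\tau^n(D)$ stabilize to a subspace $D'\ne0$ which is spanned by $\tau(D')$. By \cite[Proposition 4.1.1]{Kat73}, $D'$ has a basis of $\tau$-fixed vectors after a finite separable extension of $k$. Such a vector is a surjection of Cartier modules $N\to\Omega^1_k$. The statement holds for its kernel by induction, and it holds for $\Omega^1_k$.
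\end{proof}

\begin{remark}
The passage from $N$ to $D$ is the case of a field of the duality between Cartier modules and Frobenius modules. For this duality, its compatibility with fixed points, and the \'etale-local surjectivity of $\kappa-1$ over $F$-finite schemes, see Baudin--R\"ulling \cite[Theorem B and \S3]{BR26}. We need surjectivity on $N$ itself, which is where the Brauer group enters.
\end{remark}

\subsection{Divisibility}

\begin{thm}\label{thm:divisible}
Let $\ell$ be a prime, let $k$ be a field with $\dim_\ell k\le1$, and let $B$ be a regular affine $k$-algebra of pure dimension $1$. Then $SK_1(B)$ is $\ell$-divisible.
\end{thm}

\begin{proof}
We may assume that $B$ is a domain, with fraction field $K$. By localization, $SK_1(B)$ is the cokernel of the tame symbol $K_2(K)\to\bigoplus_xk(x)^\times$, where $x$ runs over the closed points. We must show that
\begin{equation}\label{eq:tame}
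K_2(K)\longrightarrow\bigoplus_xk(x)^\times/\ell
\end{equation}
is surjective.

For $\ell\ne\chr k$ we recall the argument of \cite{Sus82}. There is an exact sequence
\[
H^2(K,\mu_\ell^{\otimes2})\longrightarrow\bigoplus_xH^1(k(x),\mu_\ell)\longrightarrow H^3(B,\mu_\ell^{\otimes2}).
\]
The last group vanishes, since $\cd_\ell k\le 1$ and affine curves over a separably closed field have cohomological dimension at most $1$. The Merkurjev--Suslin theorem now gives the claim.

Let $\ell=p=\chr k$. If $k$ is perfect, the target of \eqref{eq:tame} is zero. So assume $[k:k^p]=p$. Then $[k(x):k(x)^p]=p$ for all $x$, and $[K:K^p]=p^2$.

\emph{Step 1: residues.}
For each $x$, choose a uniformizer $\pi$ of $B_x$ and a unit $u$ with $u(x)\notin k(x)^p$. The elements $\pi^iu^j$ with $0\le i,j<p$ form a basis of $B_x$ over $B_x^p$. Put $\vartheta_x=\dlog\pi\wedge\dlog u$. Then $\Omega^2_{B_x}=\pi B_x\vartheta_x$, and the Cartier operator of $\Omega^2_K$ is given by
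\[
C\Bigl(\sum_{i,j}f_{ij}^p\pi^iu^j\,\vartheta_x\Bigr)=f_{00}\,\vartheta_x .
\]
So $C$ preserves $B_x\vartheta_x$ and $\pi B_x\vartheta_x$, and it commutes with the residue $f\vartheta_x\mapsto f(x)\dlog u(x)$. Let $M\subset\Omega^2_K$ consist of the forms with at most simple poles on $\Spec B$. Since $\Spec B$ is affine, we obtain an exact sequence, compatible with $C$,
\begin{equation}\label{eq:res}
0\longrightarrow\Omega^2_B\longrightarrow M\longrightarrow\bigoplus_x\Omega^1_{k(x)}\longrightarrow0 .
\end{equation}

\emph{Step 2: $C-1$ is surjective on $\Omega^2_B$.}
We use Anderson's contraction argument \cite{And00}. Choose a Noether normalization $k[T]\subset B$ and generators $m_1,\dots,m_r$ of $\Omega^2_B$ over $k[T]$. Let $N_n$ be the $k$-span of the $T^jm_i$ with $j\le n$. Fix $t\in k\setminus k^p$, and choose $c$ such that $C(t^\alpha T^\beta m_i)\in N_c$ for all $i$ and all $0\le\alpha,\beta<p$. The formula
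\[
C(\lambda^pt^\alpha T^{pj+\beta}m_i)=\lambda T^jC(t^\alpha T^\beta m_i)
\]
shows that $C(N_n)\subset N_{\lfloor n/p\rfloor+c}$. Thus $N_n$ is a finite-dimensional Cartier module over $k$ for $n\ge2c$. These modules exhaust $\Omega^2_B$, and Proposition \ref{prop:surj} applies to each of them.

\emph{Step 3: conclusion.}
Let $(b_x)\in\bigoplus_xk(x)^\times$. By \eqref{eq:res}, some $\eta\in M$ has residues $\dlog b_x$. These are fixed by $C$, so $(C-1)\eta\in\Omega^2_B$. By Step 2, we may subtract an element of $\Omega^2_B$ and assume that $C\eta=\eta$. The Bloch--Kato--Gabber theorem \cite[Theorem 2.1]{BK86} says that the fixed forms are the image of $\dlog\colon K_2(K)\to\Omega^2_K$. Write $\eta=\dlog\xi$. The residue of $\dlog\xi$ at $x$ is $\dlog$ of the tame symbol of $\xi$, normalized by $\{\pi,u\}\mapsto u(x)$. Since $\dlog$ is injective on $k(x)^\times/p$, the element $\xi$ maps to $(b_x)$ under \eqref{eq:tame}.
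\end{proof}

\section{Unimodular rows and cancellation}\label{sec:cancel}

For this whole section, we fix $d\ge2$ and a field $k$ with $\dim_\ell k\le1$ for all primes $\ell\le d$.

\subsection{Restriction to a regular curve}

A reduced $k$-algebra need not have any smooth point, so we use the following form of Bertini's theorem.

\begin{lemma}\label{lem:bertini}
Let $A$ be an affine algebra over an infinite field $k_0$. Let $I\subset A$ be an ideal and $a\in A$ an element with $aA+I=A$. Let $\cE_1,\dots,\cE_r$ be quotients of $\Omega^1_{A/k_0}$ such that
\[
\dim_{k(x)}\cE_\nu\otimes k(x)\ge\dim\overline{\{x\}}\qquad\text{for all }\nu\text{ and all }x\in\Spec A.
\]
Then for any finite set $\Sigma\subset\Spec A$ there is $b\in a+I$ such that $V(b)\cap\Sigma=\emptyset$, and such that $db\ne0$ in $\cE_\nu\otimes k(x)$ for all $\nu$ and all $x\in V(b)$.
\end{lemma}

\begin{proof}
Choose generators $g_i$ of $I$ and generators $z_j$ of the algebra $A$, with $z_0=1$. Consider $b=a+\sum c_{ij}g_iz_j$, where $c=(c_{ij})\in\bA^n_{k_0}$. No such $b$ vanishes at a point of $V(I)$. If $g_i(x)\ne0$, the vectors $(g_iz_j,d(g_iz_j))$ span $k(x)\oplus(\cE_\nu\otimes k(x))$.

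Stratify $\Spec A\setminus V(I)$ by finitely many integral subschemes $S$ on which $\cE_\nu$ is locally free. Its rank $\rho$ on $S$ is at least $\dim S$. The conditions $b=0$ and $db=0$ define an affine subbundle of $S\times\bA^n$ of codimension $1+\rho$. This has dimension less than $n$, so its image in $\bA^n$ is not dense. Vanishing of $b$ at a point of $\Sigma$ also confines $c\in k_0^n$ to a proper affine subspace. A general $c\in k_0^n$ therefore works.
\end{proof}

The hypothesis holds for $\cE=\Omega^1_{A/k_0}$, whose fibre at $x$ surjects onto $\Omega^1_{k(x)/k_0}$. In this case $b\notin\mathfrak m_x^2$ for $x\in V(b)$. Hence $A/b$ is regular wherever $A$ is.

\begin{corollary}\label{cor:curve}
Assume that $k$ is infinite, and let $A$ be a reduced affine $k$-algebra of dimension at most $d$. Every $E_{d+1}(A)$-orbit in $\Um_{d+1}(A)$ contains a row $(a_0,\dots,a_d)$ such that $A/(a_2,\dots,a_d)$ is zero or regular of pure dimension $1$.
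\end{corollary}

\begin{proof}
Let $V(J)$ be the union of the non-regular locus and of the components of dimension less than $d$. Since $\dim A/J<d$, the group $E_{d+1}(A/J)$ is transitive on $\Um_{d+1}(A/J)$ \cite[V, \S3]{Bas68}. So we may assume $a_d\equiv1\bmod J$. Apply Lemma \ref{lem:bertini} to $a_d$ and $I=J\cdot(a_0,\dots,a_{d-1})$, with $\Sigma$ the set of generic points. This makes $A/a_d$ zero or regular of pure dimension $d-1$. Now apply the lemma over $A/a_d$ to $a_{d-1}$ and $I=(a_0,\dots,a_{d-2})$, and continue down to $a_2$. All these changes are elementary transformations, and they lift to $A$.
\end{proof}

\subsection{The Mennicke symbol of a curve}

Let $A$ be Noetherian of dimension at most $d$. Van der Kallen has shown that $G=\Um_{d+1}(A)/E_{d+1}(A)$ is an abelian group, in which the following relations hold whenever the rows involved are unimodular \cite[Theorem 4.1 and Lemma 3.5]{vdK89}:
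\begin{align}
[xz^2,\underline a]&=[x,\underline a]+[z^2,\underline a],\label{eq:square}\\
[q,\underline a]&=[r,\underline a]+[1+q,\underline a]\qquad\text{if }r(1+q)\equiv q\bmod(\underline a).\label{eq:weak}
\end{align}
Here $\underline a=(a_1,\dots,a_d)$.

\begin{construction}
Fix $a_2,\dots,a_d\in A$, and put $B=A/(a_2,\dots,a_d)$. We define
\[
w\colon\Um_2(B)\to G,\qquad w(x,y)=[\tilde x,\tilde y,a_2,\dots,a_d],
\]
where $\tilde x,\tilde y$ are arbitrary lifts. This map is well defined and $E_2(B)$-invariant.
\end{construction}

\begin{proposition}\label{prop:mennicke}
Assume that $k$ is infinite and that $B$ is a regular affine $k$-algebra of pure dimension $1$. Then
\[
w(xx',y)=w(x,y)+w(x',y)\qquad\text{for all }(xx',y)\in\Um_2(B).
\]
\end{proposition}

\begin{proof}
None of the three terms changes if we add a multiple of $xx'$ to $y$, or a multiple of $y$ to $x$ or $x'$. By Lemma \ref{lem:bertini}, we may assume that $B/y$ is a finite product of fields.

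For fixed $y$, the difference $\delta(x,x')=w(xx',y)-w(x,y)-w(x',y)$ is a function on pairs of units of $B/y$. By \eqref{eq:square} it depends only on their square classes. By \eqref{eq:weak}, we have $\delta(r,(1-r)^{-1})=0$ whenever $r$ and $1-r$ are units. It is therefore enough to solve
\begin{equation}\label{eq:conic}
x'=u^2-xv^2\qquad\text{with }u,v\ne0
\end{equation}
in each residue field of $B/y$. Indeed, $r=x(v/u)^2$ and $(1-r)^{-1}$ then have the square classes of $x$ and $x'$.

If $\chr k\ne2$, these residue fields are infinite and have $\cd_2\le1$. So the conic \eqref{eq:conic} has infinitely many points, and at most four of them have $uv=0$. If $k$ is perfect of characteristic $2$, then $x'$ is a square in $B/y$, and \eqref{eq:square} applies directly.

It remains to treat $\chr k=2$ and $[k:k^2]=2$. Then $B$ is an affine $k^2$-algebra, and $\Omega^1_B=\Omega^1_{B/k^2}$ is locally free of rank $2$. Let $K_j$ be the fraction fields of the components of $B$. The set $yB$ spans $K_j$ over $K_j^2$. Hence, for a given line over $K_j^2$ in $K_j$, the elements $\lambda\in B$ for which $x+\lambda y$ lies on this line form a proper affine $k^2$-subspace of $B$, possibly empty. The same holds for $x'$. Finitely many such subspaces do not cover $B$. After changing first $x$ and then $x'$, we may thus assume that none of $x$, $x'$, $xx'$ is a square in any $K_j$.

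For $g\in\{x,x',xx'\}$, the form $dg$ now has finitely many zeros. Apply Lemma \ref{lem:bertini} over $k^2$ to $y$, to $I=xx'B$ and to the three modules $\Omega^1_B/B\,dg$, with $\Sigma$ consisting of these zeros and the generic points. At each zero $z$ of the new $y$, the forms $dy$ and $dg$ are linearly independent. So $y$ is a uniformizer at $z$, and $dg$ is non-zero in
\[
\Omega^1_{k(z)}=(\Omega^1_B\otimes k(z))/k(z)\,dy .
\]
Thus $x$, $x'$ and $xx'$ are non-squares in $k(z)$. As $[k(z):k(z)^2]=2$, we can write $x'=u^2+xv^2$ in $k(z)$. We have $v\ne0$ because $x'$ is not a square, and $u\ne0$ because $xx'$ is not a square.
\end{proof}

\subsection{The cancellation theorem}

\begin{proposition}\label{prop:rows}
Let $A$ be an affine $k$-algebra of dimension at most $d$, let $I\subset A$ be an ideal, and let $v\in\Um_{d+1}(A)$ satisfy $v\equiv e\bmod I$. Then $v=eg$ for some $g\in\SL_{d+1}(A)$ with $g\equiv1\bmod I$.
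\end{proposition}

\begin{proof}
Suppose first that $I=A$. If $k$ is finite, then $A$ has stable rank at most $d$ \cite[\S17]{SV76}, so $E_{d+1}(A)$ is transitive on $\Um_{d+1}(A)$. Let $k$ be infinite. Completability can be checked modulo nilpotents, so we may assume that $A$ is reduced. We may also assume that $v=(a_0,\dots,a_d)$ is as in Corollary \ref{cor:curve}. If $B=A/(a_2,\dots,a_d)$ is zero, then $v\in eE_{d+1}(A)$.

Otherwise $B$ is a product of Dedekind domains. Send a row in $\Um_2(B)$ to the class in $SK_1(B)$ of any matrix in $\SL_2(B)$ completing it. This map is surjective, and it is universal among $E_2(B)$-invariant maps to groups that are multiplicative in the first entry (\cite{BMS67}, \cite[VI, \S2]{Bas68}). By Proposition \ref{prop:mennicke}, $w$ factors through it. By Theorem \ref{thm:divisible}, $SK_1(B)$ is divisible by $d!$. Hence the class of $(a_0,a_1)$ equals that of some row $(b_0^{d!},b_1)$, and
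\[
[v]=[b_0^{d!},b_1,a_2,\dots,a_d]\quad\text{in }G .
\]
By Suslin's theorem \cite{Sus77b}, a unimodular row of length $d+1$ whose first entry is a $d!$-th power is completable. So $v$ is completable.

For general $I$, consider $A'=A\times_{A/I}A$. It is finite over $A$, hence affine of dimension at most $d$. The row $(v,e)$ is unimodular over $A'$, so it is the first row of some $(g_1,g_2)\in\SL_{d+1}(A')$. Take $g=g_2^{-1}g_1$.
\end{proof}

\begin{thm}[Sufficiency in Theorem \ref{A}]\label{thm:cancel}
Let $A$ be an affine $k$-algebra of dimension at most $d$. Every projective $A$-module $P$ of rank $d$ is cancellative.
\end{thm}

\begin{proof}
We use the standard reduction to relative rows (compare \cite{Sus77a,Bha03}). We may assume that $A$ is reduced. By Bass's cancellation theorem, it suffices to show that every unimodular element $m\in A\oplus P$ is the image of $(1,0)$ under an automorphism.

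The module $P$ is free over the total ring of fractions. So there are a non-zero-divisor $s$ and a free submodule $F\cong A^d$ with $sP\subset F\subset P$. Since $\dim A/s^2<d$, the automorphisms
\[
(b,z)\mapsto(b,z+bz_0),\qquad(b,z)\mapsto(b+\varphi(z),z),
\]
with $z_0\in P$ and $\varphi\in P^\vee$, generate a group which is transitive on the unimodular elements of $(A\oplus P)/s^2$ \cite[IV, \S3]{Bas68}. We may therefore assume that
\[
m-(1,0)\in s^2(A\oplus P)\subset s(A\oplus F).
\]
Then $m$ is a unimodular element of $A\oplus F=A^{d+1}$, as one checks modulo $s$ and after inverting $s$. Proposition \ref{prop:rows} gives $g\equiv1\bmod s$ with $m=eg$. Both $g$ and $g^{-1}$ have the form $1+sh$, so they preserve the submodule $A\oplus P$ of $A[1/s]^{d+1}$. Thus $g$ is the required automorphism.
\end{proof}

The argument of Rao--van der Kallen \cite{RvdK94} now applies without a perfectness assumption.

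\begin{corollary}
Assume that $\dim_\ell k\le1$ for all primes $\ell\le d+1$. If $A$ is a regular affine $k$-algebra of dimension $d$, then $\SL_{d+1}(A)/E_{d+1}(A)\cong SK_1(A)$.
\end{corollary}

\begin{proof}
By the stability theorem of Bass and Vaserstein, it suffices to show that $\sigma\in\SL_{d+1}(A)$ is elementary whenever $1\oplus\sigma\in E_{d+2}(A)$. Choose $\alpha\in E_{d+2}(A[T])$ with $\alpha(0)=1$ and $\alpha(1)=1\oplus\sigma$. By Proposition \ref{prop:rows} in dimension $d+1$, there is $\beta\in\SL_{d+2}(A[T])$ with $e\beta=e\alpha$ and $\beta\equiv1\bmod T^2-T$. The first row of $\alpha\beta^{-1}$ is $e$. Its lower right block $\gamma\in\SL_{d+1}(A[T])$ satisfies $\gamma(0)=1$ and $\gamma(1)=\sigma$. For regular $A$ of finite type over a field and $n\ge3$, one has $\GL_n(A[T])=E_n(A[T])\GL_n(A)$ \cite{Vor81}. So $\gamma$ is elementary, and hence so is $\sigma$.
\end{proof}

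\section{Stably free modules from non-norms}\label{sec:example}

From now on $k$ is arbitrary. Let $L$, $f$, $\ell$, $U$ and $d\ge\ell$ be as in Theorem \ref{B}. We put
\[
X=U^d=\Spec A,\qquad \overline X=(\bP^1_k)^d,\qquad Y=\overline X\setminus X,\qquad x_0=(\infty,\dots,\infty).
\]
The boundary $Y$ is the union of the divisors $Y_i=\{f(T_i)=0\}$, each of which is an $L$-scheme.

\subsection{An invariant of unimodular rows}

By the Gersten resolution, $H^d(X,\cK_{d+1})$ is the quotient of $\bigoplus_xk(x)^\times$, taken over the closed points of $X$, by the tame symbols on curves in $X$. Taking norms gives a homomorphism
\[
\deg\colon H^d(X,\cK_{d+1})\longrightarrow k^\times/N_{L/k}(L^\times).
\]
It is well defined by the reciprocity law on complete curves, because the residue fields of $Y$ contain $L$. Its target is killed by $\ell$.

\begin{construction}
Let $y_0,\dots,y_d$ be the coordinates of $\bA^{d+1}$, and put
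\[
Z=\{y_1=\dots=y_d=0\}\subset\bA^{d+1}\setminus0 .
\]
On the neighbourhood $\bG_m\times\bA^d$ of $Z$, multiply the unit $y_0$ by the pullback of the generator of $H^d_{\{0\}}(\bA^d,\cK_d)=\bZ$. The product has support in $Z$. By excision it defines a class
\[
\theta\in H^d(\bA^{d+1}\setminus0,\cK_{d+1}).
\]
We regard a row $v\in\Um_{d+1}(A)$ as a morphism $X\to\bA^{d+1}\setminus0$. Its invariant is $\deg v^*\theta$.
\end{construction}

\begin{lemma}\label{lem:value}
For every $a\in k^\times$, the row $v_a$ is unimodular, and $\deg v_a^*\theta=a^{\pm1}$.
\end{lemma}

\begin{proof}
Write $v_a=(b_0,\dots,b_d)$. The common zeros of $b_1,\dots,b_d$ are the points of $\{0,\infty\}^d$. We have $b_0(x_0)=a$, and $b_0=1$ at the other points of this set. So $v_a$ is unimodular.

By construction, $v_a^*\theta$ is a sum of classes $b_0(z)^{n_z}\in H^d_{\{z\}}(X,\cK_{d+1})=k^\times$, where $z\in\{0,\infty\}^d$ and $n_z\in\bZ$. The function $T^{\ell-1}/f(T)$ has a simple zero at $\infty$. Hence $(b_1,\dots,b_d)\colon X\to\bA^d$ is \'etale at $x_0$, and $n_{x_0}=\pm1$.
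\end{proof}

To control completable rows we use Gillet's Chern classes \cite{Gil81}. These are homomorphisms $c_i\colon K_1(S)\to H^{i-1}(S,\cK_i)$, natural in the smooth $k$-variety $S$. We need the following computation.

\begin{thm}[{Suslin \cite[\S2]{Sus91}}]\label{thm:SL}
Let $\alpha\in K_1(\SL_n)$ be the class of the universal matrix. Then $H^*(\SL_n,\cK_*)$ is a free $K_*(k)$-module with basis the products $c_{i_1}(\alpha)\cdots c_{i_r}(\alpha)$, where $r\ge0$ and $2\le i_1<\dots<i_r\le n$.
\end{thm}

Comparing bidegrees, we obtain
\begin{equation}\label{eq:SL}
H^d(\SL_{d+1},\cK_{d+1})=\bZ\,c_{d+1}(\alpha),\qquad H^d(\SL_n,\cK_{d+1})=0\quad\text{for }n\le d .
\end{equation}

\subsection{The group \texorpdfstring{$K_1(X)$}{K1(X)}}

\begin{lemma}\label{lem:K1}
The group $K_1(X)$ is generated by the images of $K_1(\overline X)$ and $\GL_\ell(A)$.
\end{lemma}

\begin{proof}
Let $\pi$ denote the projection from the base change to $L$. The localization sequence
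\[
K_1(\overline X)\longrightarrow K_1(X)\xrightarrow{\ \partial\ }G_0(Y)\longrightarrow K_0(\overline X)
\]
receives a map $\pi_*$ from the corresponding sequence over $L$. The map $G_0(Y_L)\to G_0(Y)$ is surjective, since $\pi$ has a section over each $Y_i$. The map $K_0(\overline X_L)\to K_0(\overline X)$ is injective, since $\pi^*$ is an isomorphism between these free abelian groups and $\pi_*\pi^*=\ell$.

Given $\xi\in K_1(X)$, write $\partial\xi=\pi_*\eta$. Then $\eta$ maps to zero in $K_0(\overline X_L)$, so $\eta=\partial\xi'$ for some $\xi'\in K_1(X_L)$. Hence $\xi-\pi_*\xi'$ comes from $K_1(\overline X)$.

As $L/k$ is normal, $U_L$ is the complement in $\bA^1_L$ of a finite set $\Sigma$ of rational points. For a regular $L$-variety $S$, localization and homotopy invariance give
\[
K_0(S\times_LU_L)=K_0(S),\qquad K_1(S\times_LU_L)=K_1(S)\oplus\bigoplus_{\sigma\in\Sigma}[z-\sigma]\cdot K_0(S),
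\]
where $z$ is the coordinate on $\bA^1_L$. By induction on the number of factors, $K_1(X_L)$ consists of classes of units. So $\xi'$ is the class of a unit of $A\otimes_kL$. Then $\pi_*\xi'$ is the class of multiplication by this unit on $A\otimes_kL\cong A^\ell$.
\end{proof}

\begin{proposition}\label{prop:vanish}
The homomorphism $\deg\circ\,c_{d+1}$ is trivial on $K_1(X)$.
\end{proposition}

\begin{proof}
We check this on the generators of Lemma \ref{lem:K1}. The class of a matrix in $\GL_\ell(A)$ is the sum of a class pulled back from $\SL_\ell$ and a class pulled back from $\bG_m$. The map $c_{d+1}$ kills the first by \eqref{eq:SL}, as $\ell\le d$. It kills the second because $\dim\bG_m<d$.

By the projective bundle formula, $K_1(\overline X)$ is generated by products $[b]\cdot[M]$, where $b\in k^\times$ and $M=\cO(m_1,\dots,m_d)$. Since $X$ is affine, $M|_X$ is the pullback of $\cO(1)$ under a morphism $X\to\bP^n$, with $n\ge d$. So the restriction of $[b]\cdot[M]$ to $X$ is a pullback of the class $[z]\cdot[\cO(1)]\in K_1(\bG_m\times\bP^n)$, where $z$ is the coordinate on $\bG_m$. If $h$ is the hyperplane class, then
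\[
H^d(\bG_m\times\bP^n,\cK_{d+1})=k[z^{\pm1}]^\times\cdot h^d .
\]
The class $c_{d+1}([z]\cdot[\cO(1)])$ vanishes on $z=1$, so it is an integer multiple of $[z]\cdot h^d$. Therefore $c_{d+1}([b]\cdot[M|_X])$ is an integer multiple of $[b]\cdot c_1(M|_X)^d$, where $c_1$ is the usual divisor class. On $\overline X$ we have
\[
c_1(M)^d=d!\,m_1\cdots m_d\,[x_0].
\]
The degree of our class is thus a power of $b^{d!}$. It is trivial because $\ell$ divides $d!$.
\end{proof}

\subsection{Failure of cancellation}

\begin{thm}[Theorem \ref{B}]\label{thm:example}
If $a\in k^\times$ is not a norm from $L$, then $v_a$ is not completable.
\end{thm}

\begin{proof}
Suppose that $v_a$ is the first row of $g\in\SL_{d+1}(A)$. By \eqref{eq:SL}, the pullback of $\theta$ along the first row map $\SL_{d+1}\to\bA^{d+1}\setminus0$ is an integer multiple of $c_{d+1}(\alpha)$. Hence $v_a^*\theta$ is an integer multiple of $c_{d+1}([g])$. Its degree is trivial by Proposition \ref{prop:vanish}, which contradicts Lemma \ref{lem:value}.
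\end{proof}

\begin{corollary}[Necessity in Theorem \ref{A}]\label{cor:necessary}
Let $k$ be a field for which $\dim_\ell k\le1$ fails, and let $d\ge\ell$. Then some smooth affine $k$-algebra of dimension $d$ carries a non-free stably free module of rank $d$.
\end{corollary}

\begin{proof}
Suppose first that $\ell=p=\chr k$ and $[k:k^p]>p$. For $s\notin k^p$, the norms from $L=k(s^{1/p})$ lie in $k^p(s)\neq k$. So Theorem \ref{thm:example} applies.

Otherwise there are a finite separable extension $k'/k$ and a class $0\ne\beta\in\Br(k')[\ell]$. Let $k''/k'$ be a finite Galois splitting field of $\beta$. The class $\beta$ remains non-zero over the fixed field of a Sylow $\ell$-subgroup, and $k''$ is reached from this field by cyclic extensions of degree $\ell$. So $\beta$ dies at some cyclic step $L/k_1$. This gives
\[
k_1^\times/N_{L/k_1}(L^\times)=\Br(L/k_1)\ne0 .
\]
Apply Theorem \ref{thm:example} over $k_1$. The resulting algebra is smooth over $k$, since $k_1/k$ is separable.
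\end{proof}

\begin{corollary}[Corollary \ref{C}]\label{cor:sep}
Let $k$ be separably closed of characteristic $p>0$, and let $d\ge2$. Condition \textup{(1)} of Theorem \ref{A} holds if and only if $d<p$ or $[k:k^p]\le p$. If $k$ is imperfect and $d\ge p$, there is a non-free stably free module of rank $d$ on a smooth affine $k$-variety of dimension $d+1$.
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{A}, as $\Br(k)=0$. For the second, take $L=k(s^{1/p})$ with $s\notin k^p$, and let $a$ be the coordinate on $\bG_m$. Then $v_a$ is a unimodular row on $X\times\bG_m$. Every norm from $L(a)$ to $k(a)$ has $a$-adic valuation divisible by $p$, so $a$ is not a norm. By Theorem \ref{thm:example}, $v_a$ is not completable on the generic fibre $X_{k(a)}$. Hence it is not completable on $X\times\bG_m$.
\end{proof}

\end{document}
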